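\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\hs}[1]{\lVert #1\rVert_{\dot H^s}}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Coulomb--Sobolev and Faber--Krahn inequalities]{Sharp Coulomb--Sobolev inequalities and\\ the stability of the fractional Faber--Krahn inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\in\N$ and $s>0$ we find the best constant and all optimizers in the inequality
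\[
\Bigl(\int_{\R^d}\varphi\Bigr)^2\le K\,\hs{\varphi}^2\iint_{\{\varphi\ne0\}\times\{\varphi\ne0\}}\frac{\dif x\dif y}{|x-y|^{d-2s}},
\]
which is the limiting case $q=0$ of the endpoint Coulomb--Sobolev inequality. For $s\le1$ we prove the Kohler-Jobin inequality for $(-\Delta)^s$ and use it to extend the result to all subcritical $L^p$ norms. As a consequence we obtain the quantitative fractional Faber--Krahn inequality with the optimal exponent $2$ and an explicit constant. We also obtain the Saint-Venant inequality for every order $s\le d/2$, although neither the maximum principle nor Schwarz symmetrization is available for $s>1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

\subsection{Introduction}
Coulomb--Sobolev inequalities are scaling invariant estimates of the form
\begin{equation}\label{CS}
\|\varphi\|_{L^p(\R^d)}\le C\,\hs{\varphi}^{\beta}\Bigl(\iint_{\R^d\times\R^d}\frac{|\varphi(x)|^q|\varphi(y)|^q}{|x-y|^{d-\alpha}}\dif x\dif y\Bigr)^{\gamma},
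\qquad \hs{\varphi}^2=\int_{\R^d}|\xi|^{2s}|\widehat\varphi|^2\dif\xi .
\end{equation}
They go back to Lions \cite{Lions} and were developed in \cite{Ruiz,BFV,MMVS}. For $q\ge1$ their range of validity was determined by Bellazzini, Ghimenti, Mercuri, Moroz and Van Schaftingen \cite{BGMMV}: the exponent $p$ lies between the endpoint $\frac{2(2qs+\alpha)}{2s+\alpha}$ and the Sobolev exponent. The main physical examples have $\alpha=2s$, with $(d,s)=(3,1)$ for Thomas--Fermi--Dirac--von Weizs\"acker models and $(d,s)=(2,\frac12)$ for graphene.

The first open question in \cite{BGMMV} is whether the best constant in \eqref{CS} is the same as for radial functions. Its authors suggest that it might not be when $p$ is close to the endpoint. The difficulty is that symmetrization lowers the kinetic energy but raises the Coulomb energy. The same competition occurs in the liquid drop problem, recently solved in $\R^3$ by Chodosh and Gianocca \cite{CG}.

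We answer this question for $\alpha=2s$ in the limiting case $q=0$, where $|\varphi|^q$ is read as the characteristic function of $\Omega_\varphi=\{\varphi\ne0\}$. The Coulomb term is then $\D(\Omega_\varphi)$, with
\[
\D(\Omega)=\iint_{\Omega\times\Omega}\frac{\dif x\dif y}{|x-y|^{d-2s}},
\]
and the endpoint is $p=1$. We do not settle the question in the range $q\ge1$ of \cite{BGMMV}.

The case $q=0$ is of particular interest because it compares the Coulomb energy of a set with its principal frequencies. For a measurable set $\Omega\subset\R^d$ with $0<|\Omega|<\infty$, let $H^s_\Omega$ be the space of real functions in $H^s(\R^d)$ that vanish almost everywhere outside $\Omega$. The torsional rigidity and the principal frequencies of $\Omega$ are
\[
T_s(\Omega)=\sup_{\varphi\in H^s_\Omega\setminus\{0\}}\frac{(\int\varphi)^2}{\hs{\varphi}^2},
\qquad
\lambda_{s,p}(\Omega)=\inf_{\varphi\in H^s_\Omega\setminus\{0\}}\frac{\hs{\varphi}^2}{\|\varphi\|_{L^p}^2},
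\]
with $T_s=0$ and $\lambda_{s,p}=\infty$ if $H^s_\Omega=\{0\}$. Thus $\lambda_{s,2}$ is the first Dirichlet eigenvalue of $(-\Delta)^s$. Our results are of three kinds.
\begin{itemize}
\item We determine the best constant and the optimizers in \eqref{CS} with $q=0$ and $\alpha=2s$, for $s\le1$ and every subcritical $p\ge1$. There is no symmetry breaking. At the endpoint, with $|\int\varphi|$ on the left, we treat every $s>0$.
\item We prove the Kohler-Jobin inequality and the sharp quantitative Faber--Krahn inequality for the fractional Laplacian.
\item We prove that balls maximize $T_s$ at fixed volume for all $s\le d/2$.
\end{itemize}

\subsection{Coulomb--Sobolev inequalities}
We begin with the endpoint.

\begin{thm}[Sharp endpoint inequality]\label{t:end}
Let $d\in\N$ and $s>0$. If $\varphi\in H^s(\R^d)$ and $|\Omega_\varphi|<\infty$, then
\begin{equation}\label{e:end}
\Bigl(\int_{\R^d}\varphi\Bigr)^2\le K_{d,s}\,\hs{\varphi}^2\,\D(\Omega_\varphi),
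\qquad
K_{d,s}=\frac{s\,\Gamma(\frac d2)^2}{16^s\,\pi^{\frac{d-1}2}\,\Gamma(s+\frac12)\,\Gamma(s+\frac d2)}.
\end{equation}
Equality holds if and only if $\varphi(x)=c\,(R^2-|x-x_0|^2)_+^s$ with $c\in\R$, $R>0$ and $x_0\in\R^d$. Consequently
\begin{equation}\label{e:TD}
T_s(\Omega)\le K_{d,s}\,\D(\Omega),
\end{equation}
with equality if and only if $\Omega$ is a ball.
\end{thm}

In the two physical cases $K_{3,1}=\frac1{24\pi}$ and $K_{2,1/2}=\frac1{4\pi}$. To state the result for other values of $p$, put
\[
\vartheta=\frac{2d-p(d-2s)}{p(d+2s)} .
\]

\begin{thm}[Symmetry of optimizers]\label{t:p}
Let $0<s\le1$, $d>2s$ and $1\le p<\frac{2d}{d-2s}$. If $\varphi\in H^s(\R^d)$ and $0<|\Omega_\varphi|<\infty$, then
\begin{equation}\label{e:p}
\lambda_{s,p}(B_1)\,\|\varphi\|_{L^p}^2\le\hs{\varphi}^2\Bigl(\frac{\D(\Omega_\varphi)}{\D(B_1)}\Bigr)^{\vartheta}.
\end{equation}
Equality holds if and only if $\Omega_\varphi$ is a ball and $\varphi$ attains $\lambda_{s,p}(\Omega_\varphi)$. In particular optimizers exist, and each of them is radial about some point.
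\end{thm}

Theorem~\ref{t:p} follows from Theorem~\ref{t:end} and the next result. For $s=1$ that result is due to Kohler-Jobin \cite{KJ}, and to Brasco \cite{Brasco} for general $p$. Their proofs use the coarea formula. We know of no earlier proof for $s<1$.

\begin{thm}[Fractional Kohler-Jobin inequality]\label{t:KJ}
Let $d\in\N$, $0<s\le1$, $1\le p<\infty$ and $p(d-2s)<2d$. If $H^s_\Omega\neq\{0\}$, then
\begin{equation}\label{e:KJ}
\lambda_{s,p}(\Omega)\,T_s(\Omega)^\vartheta\ge\lambda_{s,p}(B_1)\,T_s(B_1)^\vartheta .
\end{equation}
\end{thm}

\begin{remark}
The closest earlier work on \eqref{e:TD} that we know is by Mazzoleni and Ruffini \cite{MR}. For $s=1$ they perturb $-T_1$ or $\lambda_{1,2}$ by a small multiple of a Riesz energy and show that balls remain optimal. For $2s<d$, inequality \eqref{e:TD} gives the exact threshold for minimizing $\eps\D-T_s$ at fixed volume. If $0\le\eps\le K_{d,s}$, balls are the only minimizers, by Riesz's rearrangement inequality. If $\eps>K_{d,s}$, there is no minimizer, since the functional is positive and tends to $0$ when the set is dispersed.
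\end{remark}

\subsection{Refined Faber--Krahn inequalities}
Let $\Omega^*$ be the centred ball with the volume of $\Omega$, and let
\[
\A(\Omega)=\inf_{x\in\R^d}\frac{|\Omega\,\triangle\,(x+\Omega^*)|}{|\Omega|},
\qquad
\sigma_{d,s}=\frac{s\,(d-2s)}{16\,d^2\,6^{\,d+2-2s}} .
\]

\begin{thm}[Sharp stability of the Faber--Krahn inequality]\label{t:FK}
Let $0<s\le1$, $d>2s$ and $1\le p<\frac{2d}{d-2s}$. Then
\begin{equation}\label{e:FK}
\frac{\lambda_{s,p}(\Omega)}{\lambda_{s,p}(\Omega^*)}\ge\Bigl(\frac{\D(\Omega^*)}{\D(\Omega)}\Bigr)^{\vartheta}\ge1+\vartheta\,\sigma_{d,s}\,\A(\Omega)^2 .
\end{equation}
If $d\ge2$, the estimate fails, with any positive constant, for every exponent smaller than $2$.
\end{thm}

For $s=1$ the exponent $2$ was obtained by Brasco, De Philippis and Velichkov \cite{BDV}. They use a selection principle and free boundary regularity, and their constant is not explicit. For $0<s<1$ the best estimate known to us is that of Brasco, Cinti and Vita \cite{BCV}, which has the exponent $3/s$. Our proof uses no regularity theory.

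\begin{thm}[Saint-Venant inequality of arbitrary order]\label{t:SV}
Let $d\in\N$ and $0<s\le\frac d2$. Then
\begin{equation}\label{e:SV}
T_s(\Omega)\le\bigl(1-\sigma_{d,s}\,\A(\Omega)^2\bigr)\,T_s(\Omega^*),
\end{equation}
and $T_s(\Omega)=T_s(\Omega^*)$ only if $\Omega$ is a ball. If $d\ge2$ and $s<\frac d2$, the exponent $2$ is optimal.
\end{thm}

For $s\le1$ the inequality $T_s(\Omega)\le T_s(\Omega^*)$ follows from symmetrization. For $s=2$ it was proved by Ashbaugh, Bucur, Laugesen and Leylekian \cite{ABLL}. We are not aware of earlier results for other $s>1$.

\begin{remark}
For open $\Omega$ one often defines $T_s$ and $\lambda_{s,p}$ with test functions in $C_c^\infty(\Omega)$. The inequalities above also hold for that definition: apply them to an exhaustion of $\Omega$ by relatively compact open sets.
\end{remark}

\subsection{Open questions}
\subsubsection{Positive $q$}
Our proof uses the fact that the restriction of an optimizer to any line is a one-dimensional optimizer. We see no reason for this to hold when $q>0$. In particular our method does not decide the case $d=3$, $s=1$, $\alpha=q=2$.

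\subsubsection{Higher orders}
We do not know whether \eqref{e:KJ} holds for $s>1$. For $s=p=2$ it would imply, together with Theorem~\ref{t:SV}, Rayleigh's inequality for the clamped plate in dimensions $d\ge4$.

\subsection{Outline}
Section~\ref{s:line} proves \eqref{e:TD} in dimension one. Section~\ref{s:end} deduces Theorem~\ref{t:end} by integrating over all lines. Integration over lines is a classical device, used by Croke \cite{Croke} for isoperimetric inequalities and by Davies \cite{Davies} and Loss and Sloane \cite{LS} for Hardy inequalities. Here it loses nothing, because every section of $(1-|x|^2)_+^s$ solves the same one-dimensional equation. Section~\ref{s:KJ} proves Theorem~\ref{t:KJ} by factoring a difference of two energies. Sections~\ref{s:stab} and~\ref{s:opt} contain the stability estimates and their optimality.

\subsection{Notation}
Sets are identified up to null sets, and the Fourier transform is unitary. We write $\langle\cdot,\cdot\rangle$ and $(\cdot,\cdot)_s$ for the scalar products of $L^2$ and $\dot H^s$. Since $|\Omega|<\infty$, the space $H^s_\Omega$ is a Hilbert space for $(\cdot,\cdot)_s$ and embeds in $L^2$. For $f\in L^2(\Omega)$, let $G_\Omega f$ be the unique maximizer of $2\langle f,\varphi\rangle-\hs\varphi^2$ on $H^s_\Omega$. Then $(G_\Omega f,\varphi)_s=\langle f,\varphi\rangle$ for $\varphi\in H^s_\Omega$, the operator $G_\Omega$ is symmetric, and
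\[
T_s(\Omega)=\langle1,G_\Omega1\rangle=\max_{\varphi\in H^s_\Omega}\Bigl(2\int\varphi-\hs\varphi^2\Bigr).
\]
The symmetric decreasing rearrangement of $f\ge0$ is $f^*$.

\section{The inequality on the line}\label{s:line}

In this section $d=1$, so that $\D(A)=\iint_{A\times A}|x-y|^{2s-1}\dif x\dif y$. Let $I=(-1,1)$. For every $s>0$ the function $(1-x^2)_+^s$ belongs to $H^s(\R)$ and satisfies $(-\Delta)^s(1-x^2)_+^s=\Gamma(2s+1)$ in $I$; see \cite{Getoor} for $s<1$ and \cite{DKK} for all $s$. Since $C_c^\infty(I)$ is dense in $H^s_I$, translation and scaling give
\begin{equation}\label{e:torsion}
G_{(a,b)}1(x)=\frac{\bigl((x-a)(b-x)\bigr)_+^s}{\Gamma(2s+1)} .
\end{equation}
In particular
\begin{equation}\label{e:interval}
T_s(I)=\frac{\pi}{4^s\,\Gamma(s+\frac12)\Gamma(s+\frac32)},\qquad
\D(I)=\frac{4^s}{s(s+\frac12)},\qquad T_s(I)=K_{1,s}\D(I).
\end{equation}

\begin{prop}\label{p:line}
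Let $s>0$ and let $A\subset\R$ be a Borel set with $0<|A|<\infty$. Then $T_s(A)\le K_{1,s}\D(A)$, with equality if and only if $A$ is an interval.
\end{prop}

For $s>\frac12$ we need a symmetrization that does not increase the $\dot H^s$ norm. We construct a linear one. It combines the change of variables behind the Stein--Weiss formula for the Hilbert transform of a characteristic function \cite{SW} with a half-plane form of Rogosinski's subordination argument \cite{Rog}.

\begin{lem}\label{l:transfer}
Let $s>0$ and $|A|=2$. For every $\varphi\in H^s_A$ there is $\widetilde\varphi\in H^s_I$ such that $\int\widetilde\varphi=\int\varphi$ and $\hs{\widetilde\varphi}\le\hs\varphi$.
\end{lem}

\begin{proof}
Let $\mathcal H^2$ be the Hardy space of the upper half-plane $\C_+$, identified with the functions in $L^2(\R)$ whose Fourier transform is supported in $[0,\infty)$. For $z\in\C_+$ set
\[
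h(z)=\int_A\frac{\dif x}{z-x},\qquad \Phi(z)=\frac{e^{h(z)}+1}{e^{h(z)}-1}.
\]
The function $-\frac1\pi\im h$ is the Poisson integral of $\mathbf 1_A$. Hence $-\pi<\im h<0$, and $\Phi$ maps $\C_+$ into itself. Since $h\in\mathcal H^2\setminus\{0\}$, its boundary values are finite and nonzero almost everywhere. We have $e^h<0$ on $A$, while $h$ is real outside $A$. So $\Phi$ has real boundary values almost everywhere, and
\begin{equation}\label{e:preimage}
\mathbf 1_I\circ\Phi=\mathbf 1_A .
\end{equation}
As $y\to\infty$ we have $iy\,h(iy)\to|A|=2$, hence $\Phi(iy)/(iy)\to1$. The Herglotz representation of $\im\Phi$ then gives
\begin{equation}\label{e:julia}
\im\Phi(z)\ge\im z\qquad\text{in }\C_+ .
\end{equation}

We check that $\Phi$ preserves Lebesgue measure on $\R$. For $\zeta\in\C_+$ the function $F_\zeta=-1/(\Phi-\bar\zeta)$ is bounded and holomorphic, so $\im F_\zeta$ is the Poisson integral of its boundary values. By monotone convergence,
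\[
\frac1\pi\int_\R\frac{\im\zeta}{|\Phi(x)-\zeta|^2}\dif x=\lim_{y\to\infty}y\im F_\zeta(iy)=1 .
\]
Thus the image of Lebesgue measure under $\Phi$ has Poisson integral identically equal to $1$, and it is therefore Lebesgue measure.

It follows that $Uf=f\circ\Phi$ is an isometry of $L^2(\R;\C)$ that commutes with complex conjugation. It maps $\mathcal H^2$ into itself. Indeed, the functions $(x-\bar\zeta)^{-1}$ span a dense subspace of $\mathcal H^2$, and their images $-F_\zeta$ are bounded holomorphic functions with boundary values in $L^2$. For $\Lambda>0$ and $f\in\mathcal H^2$,
\[
U(e^{i\Lambda x}f)=e^{i\Lambda x}\,e^{i\Lambda(\Phi(x)-x)}\,Uf\in e^{i\Lambda x}\mathcal H^2,
\]
because the middle factor is bounded in $\C_+$ by \eqref{e:julia}. Let $\Pi_\Lambda$ be the projection onto the frequencies $|\xi|\ge\Lambda$. By the last formula and its complex conjugate, $U$ maps the range of $\Pi_\Lambda$ into itself. Its adjoint $U^\dagger$ therefore satisfies $\Pi_\Lambda U^\dagger=\Pi_\Lambda U^\dagger\Pi_\Lambda$.

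Set $\widetilde\varphi=U^\dagger\varphi$, which is real. Then
\[
\hs{\widetilde\varphi}^2=2s\int_0^\infty\Lambda^{2s-1}\|\Pi_\Lambda\widetilde\varphi\|_{L^2}^2\dif\Lambda
\le2s\int_0^\infty\Lambda^{2s-1}\|\Pi_\Lambda\varphi\|_{L^2}^2\dif\Lambda=\hs\varphi^2 .
\]
If $f\in L^2$ vanishes on $I$, then $Uf$ vanishes on $A$ by \eqref{e:preimage}, so $\langle\widetilde\varphi,f\rangle=0$. Hence $\widetilde\varphi$ vanishes outside $I$. Finally $\int\widetilde\varphi=\langle\varphi,U\mathbf 1_I\rangle=\int\varphi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:line}]
Intervals give equality by \eqref{e:interval}. By scaling we may assume that $|A|=2$.

\smallskip\noindent
\emph{Case $s>\frac12$.} Lemma~\ref{l:transfer} gives $T_s(A)\le T_s(I)$. The map $j(x)=|A\cap(-\infty,x)|-1$ is $1$-Lipschitz and carries Lebesgue measure on $A$ to Lebesgue measure on $I$. Since $r\mapsto r^{2s-1}$ is strictly increasing, $\D(I)\le\D(A)$. Equality requires $|j(x)-j(y)|=|x-y|$ for almost all $x,y\in A$, which means that $A$ is an interval.

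\smallskip\noindent
\emph{Case $s\le\frac12$.} Now $\D(A)\le\D(I)$, so a comparison with $I$ is not enough. Let $(X_t)_{t\ge0}$ be the symmetric stable process with $\E\,e^{i\xi X_t}=e^{-t|\xi|^{2s}}$, with right continuous paths that have left limits. For $V=\eps+n\mathbf 1_{\R\setminus A}$, where $\eps,n>0$, the Feynman--Kac formula gives
\begin{align*}
\max_{\varphi\in H^s(\R)}\Bigl(2\int_A\varphi-\hs\varphi^2-\int V\varphi^2\Bigr)
&=\bigl\langle\mathbf 1_A,((-\Delta)^s+V)^{-1}\mathbf 1_A\bigr\rangle\\
&=\int_0^\infty\!\!\int_A\E\Bigl[\mathbf 1_A(x+X_t)\,e^{-\int_0^tV(x+X_\tau)\dif\tau}\Bigr]\dif x\dif t .
\end{align*}
Let $n\to\infty$. The maximizers are bounded in $H^s$ and their weak limits lie in $H^s_A$. Hence the left-hand side tends to the maximum of $2\int\varphi-\hs\varphi^2-\eps\|\varphi\|_{L^2}^2$ on $H^s_A$. On the right we use dominated convergence. Letting then $\eps\to0$, we get by monotone convergence
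\begin{equation}\label{e:FKac}
T_s(A)=\int_0^\infty\E\,|Z_t|\dif t ,
\end{equation}
where $Z_t$ is the set of $x\in A$ such that $x+X_\tau\in A$ for $\tau=t$ and for almost every $\tau\in(0,t)$.

Fix $t$ and a path, and let $m_t$ and $M_t$ be the infimum and the supremum of the path on $[0,t]$. The function $a\mapsto|(Z_t+a)\setminus A|$ is continuous. It vanishes at $a=X_t$ and, by Fubini's theorem, at $a=X_\tau$ for almost every $\tau<t$. By right continuity it vanishes at $X_\tau$ for every $\tau\le t$, and hence at $m_t$ and $M_t$. Therefore $Z_t\subset A\cap(A-m_t)\cap(A-M_t)$ up to a null set. With
\[
g(r)=|A\cap(A-r)|,\qquad k(a,b)=\bigl|\bigl((A-a)\cap(A-b)\bigr)\setminus A\bigr|,
\]
this gives
\begin{equation}\label{e:Z}
|Z_t|\le g(M_t-m_t)-k(m_t,M_t).
\end{equation}
If $A$ is an interval, then $|Z_t|=g(M_t-m_t)$.

The variable $M_t-m_t$ has the law of $t^{1/(2s)}L$, where $L=M_1-m_1\in(0,\infty)$ almost surely. Thus
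\[
\int_0^\infty\E\,g(M_t-m_t)\dif t=2s\,\E[L^{-2s}]\int_0^\infty g(r)\,r^{2s-1}\dif r=s\,\E[L^{-2s}]\,\D(A).
\]
Taking $A=I$ shows that $s\,\E[L^{-2s}]=K_{1,s}$. From \eqref{e:FKac} and \eqref{e:Z} we conclude that
\[
T_s(A)\le K_{1,s}\D(A)-\int_0^\infty\E\,k(m_t,M_t)\dif t .
\]

If $T_s(A)=K_{1,s}\D(A)$, then $k(m_t,M_t)=0$ almost surely for some $t>0$. Every pair $a<0<b$ lies in the support of the law of $(m_t,M_t)$. Indeed, fix a small $\delta>0$. With positive probability there are exactly two jumps of size larger than $\delta$ before time $t$, the first close to $a$ and the second close to $b-a$. The remaining jumps form an independent martingale of variance $O(\delta^{2-2s})$, which is uniformly small with positive probability. Since $k$ is continuous, $k(a,b)=0$ for all $a<0<b$. Hence the triples $x_1<x<x_2$ with $x_1,x_2\in A$ and $x\notin A$ form a null set, and $A$ is an interval.
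\end{proof}

\section{The endpoint inequality: Proof of Theorem~\ref{t:end}}\label{s:end}

We parametrize lines by $\ell=(\omega,y)$, with $\omega\in\Sph$ and $y\in\omega^\perp$, and set $\mathrm d\ell=|\Sph|^{-1}\dif y\dif\omega$. Fix a Borel representative of $\varphi$. Put $\varphi_\ell(t)=\varphi(y+t\omega)$ and $A_\ell=\{\varphi_\ell\neq0\}\subset\R$.

\begin{lem}\label{l:slice}
Let $\varphi\in H^s(\R^d)$ with $|\Omega_\varphi|<\infty$. For almost every $\ell$ we have $\varphi_\ell\in H^s(\R)$ and $|A_\ell|<\infty$. Moreover,
\[
\int\Bigl(\int_\R\varphi_\ell\Bigr)\dif\ell=\int_{\R^d}\varphi,\qquad
\int\hs{\varphi_\ell}^2\dif\ell=a_{d,s}\hs\varphi^2,\qquad
\int\D(A_\ell)\dif\ell=\frac2{|\Sph|}\D(\Omega_\varphi),
\]
where $\D(A_\ell)$ is the one-dimensional energy and $a_{d,s}=\frac{\Gamma(d/2)\Gamma(s+1/2)}{\sqrt\pi\,\Gamma(s+d/2)}$.
\end{lem}

\begin{proof}
The first identity and the finiteness of $|A_\ell|$ follow from Fubini's theorem. By Plancherel's theorem in $y$,
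\[
\int_{\omega^\perp}\hs{\varphi_\ell}^2\dif y=\int_{\R^d}|\xi\cdot\omega|^{2s}|\widehat\varphi|^2\dif\xi,
\]
and the mean of $|\xi\cdot\omega|^{2s}$ over $\Sph$ is $a_{d,s}|\xi|^{2s}$. For the third identity, polar coordinates give
\[
\D(\Omega_\varphi)=\frac12\int_{\Sph}\int_{\Omega_\varphi}\int_\R\mathbf 1_{\Omega_\varphi}(x+r\omega)\,|r|^{2s-1}\dif r\dif x\dif\omega ,
\]
and we write $x=y+t\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:end}]
We may assume that $\varphi\ne0$ and $\D(\Omega_\varphi)<\infty$. By Proposition~\ref{p:line}, for almost every line,
\begin{equation}\label{e:perline}
2\int_\R\varphi_\ell-\hs{\varphi_\ell}^2\le K_{1,s}\D(A_\ell).
\end{equation}
Integrating and using Lemma~\ref{l:slice}, we obtain
\begin{equation}\label{e:integrated}
2\int_{\R^d}\varphi-a_{d,s}\hs\varphi^2\le\frac{2K_{1,s}}{|\Sph|}\D(\Omega_\varphi).
\end{equation}
We apply this to $c\varphi$ and maximize over $c\in\R$. Since $2a_{d,s}K_{1,s}/|\Sph|=K_{d,s}$, the result is \eqref{e:end}.

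If $\varphi=(R^2-|x-x_0|^2)^s_+/\Gamma(2s+1)$, then every nonzero $\varphi_\ell$ has the form \eqref{e:torsion}. So \eqref{e:perline}, \eqref{e:integrated} and \eqref{e:end} are equalities.

\smallskip\noindent
\emph{Classification of the optimizers.} Suppose that equality holds in \eqref{e:end}. After multiplying $\varphi$ by a constant we have equality in \eqref{e:integrated}, hence in \eqref{e:perline} for almost every $\ell$. By Proposition~\ref{p:line}, for such $\ell$ either $\varphi_\ell=0$, or $A_\ell$ is an interval and $\varphi_\ell=G_{A_\ell}1$. Thus $\varphi\ge0$, and $f=(\Gamma(2s+1)\varphi)^{1/s}$ satisfies
\begin{equation}\label{e:parabola}
f_\ell(t)=\bigl((t-a_\ell)(b_\ell-t)\bigr)_+\qquad\text{for almost every $\ell$ and $t$},
\end{equation}
with $a_\ell\le b_\ell$.

The function $f$ is essentially bounded. Indeed, for almost every $x\in\Omega_\varphi$ and $\omega\in\Sph$, the set $\{t>0:x+t\omega\in\Omega_\varphi\}$ is an interval $(0,r(\omega))$, and $f(x)=r(\omega)r(-\omega)$. By the Cauchy--Schwarz inequality,
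\[
|\Sph|\,f(x)^{d/2}\le\int_{\Sph}r(\omega)^d\dif\omega=d\,|\Omega_\varphi| .
\]

Let $F=f+|x|^2$. By \eqref{e:parabola}, on almost every line $F$ is the maximum of $|x|^2$ and an affine function. Hence $\partial_\omega^2F\ge0$ in the sense of distributions for almost every $\omega$, and so for every $\omega$. Therefore $F$ has a convex, and in particular continuous, representative, which we use from now on.

In the open set $\{f>0\}$, formula \eqref{e:parabola} gives in the same way $\partial_\omega^2F=0$ for every $\omega$. So $f=R^2-|x-x_0|^2$ on each component, for some $R$ and $x_0$. Since $f$ vanishes on the boundary of the component, the component is the ball $B_R(x_0)$. If there were two components, a set of lines of positive measure would meet both, contradicting \eqref{e:parabola}. Thus $\varphi$ has the stated form.

\smallskip\noindent
\emph{Proof of \eqref{e:TD}.} We may assume that $\tau=G_\Omega1$ is nonzero. Applying \eqref{e:end} to $\tau$ gives $T_s(\Omega)\le K_{d,s}\D(\Omega_\tau)\le K_{d,s}\D(\Omega)$. Equality forces $\tau$ to be an optimizer and $\Omega=\Omega_\tau$, so $\Omega$ is a ball. Conversely, the optimizers show that equality holds for balls.
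\end{proof}

\section{Non-endpoint inequalities: Proof of Theorems~\ref{t:p} and~\ref{t:KJ}}\label{s:KJ}

In this section $0<s\le1$. We use the Hardy--Littlewood and Riesz rearrangement inequalities and the following standard facts; see \cite{LL,AL}.
\begin{enumerate}
\item[(i)] If $f\in H^s$, then $f_\pm\in H^s$. If $f,g\in H^s$ are nonnegative and $fg=0$, then $(f,g)_s\le0$. In particular $\hs{\,|f|\,}\le\hs f$.
\item[(ii)] If $0\le f\in H^s$, then $f^*\in H^s$ and $\hs{f^*}\le\hs f$.
\item[(iii)] The operator $P_t=e^{-t(-\Delta)^s}$ is the convolution with a positive symmetric decreasing function.
\end{enumerate}

The first lemma is a comparison principle of Talenti type. For $(-\Delta)^s$ such principles are due to Di Blasio and Volzone \cite{DV} and to Ferone and Volzone \cite{FV}. We need a version for the positive part of a solution whose right-hand side changes sign.

\begin{lem}\label{l:compare}
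Let $0\le\psi\in L^\infty(\Omega)$, $v=G_\Omega(\psi-1)$ and $O=\{v>0\}$. Assume that $|O|>0$, and put $B=O^*$ and $\psi_0=(\psi\mathbf 1_O)^*$. Then
\[
\int_\Omega(\psi+1)\,v_+\le\bigl\langle\psi_0-1,G_B(\psi_0+1)\bigr\rangle .
\]
\end{lem}

\begin{proof}
Put $w=v_+$ and $f=(\psi-1)\mathbf 1_O$. We first prove Kato's inequality
\begin{equation}\label{e:kato}
(w,\eta)_s\le\langle f,\eta\rangle\qquad\text{for }0\le\eta\in H^s(\R^d).
\end{equation}
For $\eps>0$ write $\eta=\eta_\eps+\zeta_\eps$, with $\eta_\eps=\min(\eta,w/\eps)\in H^s_\Omega$ and $\zeta_\eps=(\eta-w/\eps)_+$. Since $v_-\eta_\eps=0$, property (i) gives
\[
(w,\eta_\eps)_s\le(v,\eta_\eps)_s=\int_\Omega(\psi-1)\,\eta_\eps,
\]
and the last integral tends to $\langle f,\eta\rangle$ as $\eps\to0$. Again by (i), $(\eta-w/\eps,\zeta_\eps)_s\ge\hs{\zeta_\eps}^2$, so that
\[
(w,\zeta_\eps)_s\le\eps\bigl((\eta,\zeta_\eps)_s-\hs{\zeta_\eps}^2\bigr)\le\tfrac\eps4\hs\eta^2 .
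\]
Adding the two estimates and letting $\eps\to0$ proves \eqref{e:kato}. For $0\le\eta\in L^2(\R^d)$ we may apply \eqref{e:kato} to $P_\tau\eta$, which gives
\begin{equation}\label{e:semigroup}
\langle w-P_tw,\eta\rangle=\int_0^t(w,P_\tau\eta)_s\dif\tau\le\int_0^t\langle f,P_\tau\eta\rangle\dif\tau .
\end{equation}

Let $z=G_B(\psi_0+1)$. Replacing $z$ by $|z|^*$ does not decrease the functional of which $z$ is the unique maximizer. Hence $z$ is nonnegative and symmetric decreasing. Choose $\eta\ge0$, vanishing outside $O$, such that
\[
\eta^*=z\qquad\text{and}\qquad\langle w,\eta\rangle=\langle w^*,z\rangle .
\]
Such a function exists. By Ryff's theorem \cite{Ryff} there is a measure preserving map $\rho\colon O\to(0,|O|)$ with $w=w^\#\circ\rho$ on $O$, where $\#$ denotes the one-dimensional decreasing rearrangement, and we take $\eta=z^\#\circ\rho$.

By (iii) and Riesz's inequality, $\langle P_tw,\eta\rangle\le\langle P_tw^*,z\rangle$. So \eqref{e:semigroup} yields
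\[
\frac1t\langle w^*-P_tw^*,z\rangle\le\frac1t\int_0^t\langle f,P_\tau\eta\rangle\dif\tau .
\]
Since $w^*,z\in H^s_B$, letting $t\to0$ gives $(w^*,z)_s\le\langle f,\eta\rangle$. Using the Hardy--Littlewood inequality twice, we conclude that
\[
\int_\Omega(\psi+1)w\le\int_B(\psi_0+1)w^*=(w^*,z)_s\le\int_O(\psi-1)\eta\le\int_B(\psi_0-1)z .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:KJ}]
By (i) we have $T:=T_s(\Omega)>0$ and $\lambda_{s,1}=1/T_s$, which settles the case $p=1$. Let $p>1$, so that $0<\vartheta<1$. By scaling, $c=\lambda_{s,p}(B)^{-1}T_s(B)^{-\vartheta}$ has the same value for all balls $B$. Choose $a>0$ with $a^2c\,\vartheta\,T^{\vartheta-1}=1$. By concavity,
\begin{equation}\label{e:concave}
a^2c\,t^\vartheta-t\le a^2c\,T^\vartheta-T\qquad\text{for all }t\ge0 .
\end{equation}
Since $\langle\psi,G_\Omega\psi\rangle=\sup_\varphi\langle\psi,\varphi\rangle^2/\hs\varphi^2$, duality and (i) give
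\begin{equation}\label{e:dual}
\frac{a^2}{\lambda_{s,p}(\Omega)}=\sup\bigl\{\langle\psi,G_\Omega\psi\rangle:\ 0\le\psi\in L^\infty(\Omega),\ \|\psi\|_{L^{p'}}\le a\bigr\}.
\end{equation}

Let $\psi$ be admissible in \eqref{e:dual} and use the notation of Lemma~\ref{l:compare}. By the symmetry of $G_\Omega$,
\[
\langle\psi,G_\Omega\psi\rangle-T=\bigl\langle\psi+1,G_\Omega(\psi-1)\bigr\rangle\le\int_\Omega(\psi+1)\,v_+ .
\]
If $|O|=0$, the right-hand side vanishes. Otherwise, by Lemma~\ref{l:compare} and by \eqref{e:dual} for $B$, it is at most
\[
\langle\psi_0,G_B\psi_0\rangle-T_s(B)\le\frac{a^2}{\lambda_{s,p}(B)}-T_s(B)=a^2c\,T_s(B)^\vartheta-T_s(B).
\]
In both cases \eqref{e:concave} gives $\langle\psi,G_\Omega\psi\rangle\le a^2c\,T^\vartheta$. Taking the supremum over $\psi$, we obtain $\lambda_{s,p}(\Omega)^{-1}\le c\,T^\vartheta$, which is \eqref{e:KJ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:p}]
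By \eqref{e:TD}, which is an equality for $B_1$, and by \eqref{e:KJ},
\begin{equation}\label{e:chain}
\lambda_{s,p}(\Omega)\Bigl(\frac{\D(\Omega)}{\D(B_1)}\Bigr)^\vartheta\ge\lambda_{s,p}(\Omega)\Bigl(\frac{T_s(\Omega)}{T_s(B_1)}\Bigr)^\vartheta\ge\lambda_{s,p}(B_1)
\end{equation}
whenever $H^s_\Omega\ne\{0\}$. Both inequalities are equalities for balls, and the first is strict for all other sets. Taking $\Omega=\Omega_\varphi$ gives \eqref{e:p} and its equality cases.

On a ball, $\lambda_{s,p}$ is attained by Rellich's theorem, and a minimizer has constant sign. If $s<1$, its absolute value gives equality in (ii), so it is a translate of a symmetric decreasing function by \cite[Theorem A.1]{FS}. If $s=1$, a multiple of the minimizer is a positive solution of $-\Delta\varphi=\mu\varphi^{p-1}$ in the ball, with $\mu>0$ and zero boundary values, so it is radial by \cite{GNN}.
\end{proof}

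\section{Refined inequalities: Proof of Theorems~\ref{t:FK} and~\ref{t:SV}}\label{s:stab}

For $0<s<\frac d2$ we claim that
\begin{equation}\label{e:riesz}
\D(\Omega)\le\bigl(1-\sigma_{d,s}\,\A(\Omega)^2\bigr)\,\D(\Omega^*).
\end{equation}
Up to the value of the constant this is known; see Burchard and Chambers \cite{BC}, Fusco and Pratelli \cite{FP}, and Frank and Lieb \cite{FL}. Appendix~\ref{s:app} gives a short proof with the stated constant. For $s=\frac d2$ the claim is trivial, since then $\D(\Omega)=|\Omega|^2$ and $\sigma_{d,s}=0$.

\begin{proof}[Proof of Theorems~\ref{t:FK} and~\ref{t:SV}]
By scaling, \eqref{e:chain} holds with $\Omega^*$ in place of $B_1$. This is the first inequality in \eqref{e:FK}. The second follows from \eqref{e:riesz} and from $(1-x)^{-\vartheta}\ge1+\vartheta x$ for $0\le x<1$.

By \eqref{e:TD} we have $T_s(\Omega)/T_s(\Omega^*)\le\D(\Omega)/\D(\Omega^*)$, with equality only for balls. Together with \eqref{e:riesz} this gives \eqref{e:SV} and the equality statement. The optimality of the exponent is proved in the next section.
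\end{proof}

\section{Optimality of the exponent}\label{s:opt}

Let $d\ge2$, $L_\eps=\operatorname{diag}(e^\eps,e^{-\eps},1,\dots,1)$ and $\Omega_\eps=L_\eps B_1$, so that $\Omega_\eps^*=B_1$. Both sets are convex and symmetric about the origin. By the Brunn--Minkowski inequality, $|\Omega_\eps\cap(x+B_1)|$ is therefore largest at $x=0$. Hence $\A(\Omega_\eps)\ge c|\eps|$ for small $\eps$, with $c>0$.

Let $\varphi\in H^s_{B_1}$ be radial and put $\varphi_\eps=\varphi\circ L_\eps^{-1}\in H^s_{\Omega_\eps}$. The two functions have the same integral and the same $L^p$ norms. Since $\widehat\varphi$ is radial,
\[
\hs{\varphi_\eps}^2=\hs\varphi^2\,\frac1{|\Sph|}\int_{\Sph}|L_\eps^{-1}\omega|^{2s}\dif\omega=\bigl(1+O(\eps^2)\bigr)\hs\varphi^2,
\]
because the integral is a smooth even function of $\eps$. Taking for $\varphi$ a radial minimizer for $\lambda_{s,p}(B_1)$, or the function $(1-|x|^2)^s_+$, we find
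\[
\frac{\lambda_{s,p}(\Omega_\eps)}{\lambda_{s,p}(B_1)}\le1+C\eps^2,\qquad \frac{T_s(\Omega_\eps)}{T_s(B_1)}\ge1-C\eps^2 .
\]
So no exponent smaller than $2$ is possible in \eqref{e:FK} or \eqref{e:SV}.

\appendix
\section{Proof of claim (\ref{e:riesz})}\label{s:app}

We compare the Coulomb energy with the second moment, an idea used by Yan and Yao \cite{YY}. By scaling, let $|\Omega|=|B_1|=m$. Put $\nu=d-2s$ and
\[
\delta(r)=\bigl|\{(x,y)\in\Omega^2:|x-y|\ge r\}\bigr|-\bigl|\{(x,y)\in B_1^2:|x-y|\ge r\}\bigr| .
\]
By Riesz's inequality, $\delta\ge0$. Define $\theta\ge0$ by
\[
m^2\theta=2\int_0^6r\,\delta(r)\dif r=\iint_{\Omega^2}\min(|x-y|,6)^2\dif x\dif y-\iint_{B_1^2}|x-y|^2\dif x\dif y .
\]
Then
\[
\D(B_1)-\D(\Omega)=\nu\int_0^\infty r^{-\nu-1}\delta(r)\dif r\ge\frac{\nu\,m^2\theta}{2\cdot6^{\nu+2}},
\qquad
\D(B_1)\le m\int_{B_1}|x|^{-\nu}\dif x=\frac{d\,m^2}{2s}.
\]
So \eqref{e:riesz} follows once we show that $\A(\Omega)^2\le16\,d\,\theta$. Since $\A\le2$, we may assume that $\theta\le\frac12$.

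On $[2,\infty)$ the second term in $\delta$ vanishes, so $\delta$ is nonincreasing there and $5\delta(3)\le m^2\theta$. Since $\delta(3)=\int_\Omega|\Omega\setminus B_3(x)|\dif x$, there is a point $x_0$ such that $E=\Omega\cap B_3(x_0)$ satisfies
\[
|E|=(1-\eta)m\qquad\text{with}\quad 0\le\eta\le\tfrac\theta5\le\tfrac1{10}.
\]
Translate so that the barycentre of $E$ is the origin, and put
\[
Y=\frac1m\int_{E\triangle B_1}\bigl||x|^2-1\bigr|\dif x,\qquad M=\frac1m\int_{B_1}|x|^2\dif x\le1 .
\]
Then $\int_E|x|^2\dif x=m(M-\eta+Y)$. As $E$ has diameter at most $6$,
\[
2(1-\eta)(M-\eta+Y)=\frac1{m^2}\iint_{E^2}|x-y|^2\dif x\dif y\le2M+\theta .
\]
Hence $2(1-\eta)Y\le\theta+4\eta\le\frac95\theta$, and so $Y\le\theta$.

Let $b=|E\triangle B_1|/m\le2$ and $t=\frac b{6d}$. The shell $\{\,||x|-1|<t\,\}$ has measure at most $2dt\,e^{dt}m\le\frac12bm$, and outside it $||x|^2-1|\ge t$. Therefore $Y\ge\frac12bt=\frac{b^2}{12d}$. We conclude that
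\[
\A(\Omega)\le b+\eta\le\sqrt{12\,d\,\theta}+\frac\theta5\le4\sqrt{d\,\theta},
\]
as required.\qed

\begin{thebibliography}{99}
\bibitem{AL} F. J. Almgren and E. H. Lieb, \emph{Symmetric decreasing rearrangement is sometimes continuous}, J. Amer. Math. Soc. 2 (1989).
\bibitem{ABLL} M. S. Ashbaugh, D. Bucur, R. S. Laugesen and R. Leylekian, \emph{Fourth order Saint-Venant inequalities: maximizing torsion and mean deflection among clamped plates}, preprint.
\bibitem{BFV} J. Bellazzini, R. L. Frank and N. Visciglia, \emph{Maximizers for Gagliardo--Nirenberg inequalities and related non-local problems}, Math. Ann. 360 (2014).
\bibitem{BGMMV} J. Bellazzini, M. Ghimenti, C. Mercuri, V. Moroz and J. Van Schaftingen, \emph{Sharp Gagliardo--Nirenberg inequalities in fractional Coulomb--Sobolev spaces}, Trans. Amer. Math. Soc. 370 (2018); arXiv:1612.00243.
\bibitem{Brasco} L. Brasco, \emph{On torsional rigidity and principal frequencies: an invitation to the Kohler-Jobin rearrangement technique}, ESAIM Control Optim. Calc. Var. 20 (2014).
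\bibitem{BCV} L. Brasco, E. Cinti and S. Vita, \emph{A quantitative stability estimate for the fractional Faber--Krahn inequality}, J. Funct. Anal. 279 (2020).
\bibitem{BDV} L. Brasco, G. De Philippis and B. Velichkov, \emph{Faber--Krahn inequalities in sharp quantitative form}, Duke Math. J. 164 (2015).
\bibitem{BC} A. Burchard and G. R. Chambers, \emph{Geometric stability of the Coulomb energy}, Calc. Var. Partial Differential Equations 54 (2015).
\bibitem{CG} O. Chodosh and M. Gianocca, \emph{No compromise in the liquid drop model}, arXiv:2608.11517.
\bibitem{Croke} C. B. Croke, \emph{A sharp four dimensional isoperimetric inequality}, Comment. Math. Helv. 59 (1984).
\bibitem{Davies} E. B. Davies, \emph{Spectral theory and differential operators}, Cambridge University Press, 1995.
\bibitem{DV} G. Di Blasio and B. Volzone, \emph{Comparison and regularity results for the fractional Laplacian via symmetrization methods}, J. Differential Equations 253 (2012).
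\bibitem{DKK} B. Dyda, A. Kuznetsov and M. Kwa\'snicki, \emph{Fractional Laplace operator and Meijer G-function}, Constr. Approx. 45 (2017).
\bibitem{FV} V. Ferone and B. Volzone, \emph{Symmetrization for fractional elliptic problems: a direct approach}, Arch. Ration. Mech. Anal. 239 (2021).
\bibitem{FL} R. L. Frank and E. H. Lieb, \emph{Proof of spherical flocking based on quantitative rearrangement inequalities}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 22 (2021).
\bibitem{FS} R. L. Frank and R. Seiringer, \emph{Non-linear ground state representations and sharp Hardy inequalities}, J. Funct. Anal. 255 (2008).
\bibitem{FP} N. Fusco and A. Pratelli, \emph{Sharp stability for the Riesz potential}, ESAIM Control Optim. Calc. Var. 26 (2020).
\bibitem{Getoor} R. K. Getoor, \emph{First passage times for symmetric stable processes in space}, Trans. Amer. Math. Soc. 101 (1961).
\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, \emph{Symmetry and related properties via the maximum principle}, Comm. Math. Phys. 68 (1979).
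\bibitem{KJ} M.-T. Kohler-Jobin, \emph{Une m\'ethode de comparaison isop\'erim\'etrique de fonctionnelles de domaines de la physique math\'ematique, I}, Z. Angew. Math. Phys. 29 (1978).
\bibitem{LL} E. H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, 2001.
\bibitem{Lions} P.-L. Lions, \emph{Solutions of Hartree--Fock equations for Coulomb systems}, Comm. Math. Phys. 109 (1987).
\bibitem{LS} M. Loss and C. Sloane, \emph{Hardy inequalities for fractional integrals on general domains}, J. Funct. Anal. 259 (2010).
\bibitem{MR} D. Mazzoleni and B. Ruffini, \emph{A spectral shape optimization problem with a nonlocal competing term}, Calc. Var. Partial Differential Equations 60 (2021).
\bibitem{MMVS} C. Mercuri, V. Moroz and J. Van Schaftingen, \emph{Groundstates and radial solutions to nonlinear Schr\"odinger--Poisson--Slater equations at the critical frequency}, Calc. Var. Partial Differential Equations 55 (2016).
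\bibitem{Rog} W. Rogosinski, \emph{On the coefficients of subordinate functions}, Proc. London Math. Soc. 48 (1943).
\bibitem{Ruiz} D. Ruiz, \emph{On the Schr\"odinger--Poisson--Slater system: behavior of minimizers, radial and nonradial cases}, Arch. Ration. Mech. Anal. 198 (2010).
\bibitem{Ryff} J. V. Ryff, \emph{Measure preserving transformations and rearrangements}, J. Math. Anal. Appl. 31 (1970).
\bibitem{SW} E. M. Stein and G. Weiss, \emph{An extension of a theorem of Marcinkiewicz and some of its applications}, J. Math. Mech. 8 (1959).
\bibitem{YY} X. Yan and Y. Yao, \emph{Sharp stability for the interaction energy}, Arch. Ration. Mech. Anal. 246 (2022).
\end{thebibliography}

\end{document}
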